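\documentclass[11pt]{amsart}
\usepackage[text={420pt,650pt},centering]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\dr}{\partial}
\newcommand{\1}{\mathbf{1}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\lam}{\lambda}
\newcommand{\gs}{\mathsf{gs}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
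\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfe}{\mathsf{e}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\bmart}{\mathbf{Mart}}

\begin{document}

\title[Large deviations without convexity]{Upper large deviations for the ground-state energy of non-convex spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an upper large-deviation principle for the maximal energy of multi-species spin glasses with $\pm1$ spins, with arbitrary external fields and no convexity assumption on the covariance. The rate function is an explicit infimum over martingales. We then show that it vanishes at its minimum with exponent $1$, $6/5$ or $2$, and we determine exactly when the exponent is $2$. This classification is new already for the ground state of one-species mixed $p$-spin models. The large-deviation principle is obtained by encoding exponentially many independent samples of the disorder in one additional species.
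\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\sS$ be a finite set of species, and let $\xi$ be a power series on $\R^\sS$ with nonnegative coefficients. We assume that $\xi$ is finite everywhere, that $\xi(0)=0$, and that every variable appears in $\xi$. For each $i\in\sS$, we fix $h_i\in\R$ and integers $N_i=N_i(N)$ with $N_i/N\to\lam_i\in(0,\infty)$. A configuration is a tuple $\sigma=(\sigma^i)_{i\in\sS}$ with $\sigma^i\in\{-1,1\}^{N_i}$, and the overlaps are $R_i(\sigma,\tilde\sigma):=\sigma^i\cdot\tilde\sigma^i/N_i$. Let $H'_N$ be the centered Gaussian field with covariance $N\xi(R(\sigma,\tilde\sigma))$, and set
\begin{equation*}
H_N(\sigma):=H'_N(\sigma)+\sum_{i\in\sS}h_i\sum_{k=1}^{N_i}\sigma^i_k,
\qquad L_N:=\max_\sigma\frac{H_N(\sigma)}N.
\end{equation*}
We do not assume that $\xi$ is convex; the bipartite model $\xi(p)=p_1p_2$ is an example.

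For one species, Chen, Guionnet, Ko, Lacroix-A-Chez-Toine and Mourrat \cite{CGKLM} expressed the rate of the upper deviations of $L_N$ in terms of martingales. They deduced that this rate is quadratic near its minimum exactly when there is an external field. We extend their large-deviation principle to all the models above, and we find all possible orders of vanishing of the rate function.

Let $(W_t)_{t\ge0}$ be a Brownian motion, with expectation $\EE$. For a $[-1,1]$-valued martingale $\al_t=\al_0+\int_0^t\dot\al_r\d W_r$ in the filtration of $W$, and for $p\in[0,1]$, we write
\begin{equation*}
g_\al(t):=\EE[\al_t^2],\qquad
\sfc_\al(p):=\int_0^\infty\big(1-g_\al(t)\vee p\big)\d t,\qquad
\sfe(\al):=\lim_{t\to\infty}\EE[\al_tW_t].
\end{equation*}
Let $\bmart$ be the set of such martingales with $\sfc_\al(0)<\infty$; on this set, the last limit exists by Lemma~\ref{l.mart}. For $\al=(\al^i)\in\bmart^\sS$, we put
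\begin{gather*}
\cE(\al):=\sum_i\lam_i\big(h_i\al^i_0+\sfe(\al^i)\big),\qquad
\cC_\al(p):=\sum_i\lam_i\sfc_{\al^i}(p_i),\qquad V(\al):=\xi(\1)-\cC_\al(0),
\end{gather*}
where $\1=(1,\dots,1)$. The set of \emph{admissible} martingales is
\begin{equation*}
\cA:=\big\{\al\in\bmart^\sS\ \big|\ \forall p\in[0,1]^\sS,\ \cC_\al(p)\le\xi(\1)-\xi(p)\big\}.
\end{equation*}
It contains the constant martingale $\1$, and $0\le V\le\xi(\1)$ on $\cA$.

\begin{theorem}[Un-inverted formula for the ground-state energy]\label{t.gs}
We have
\begin{equation*}
\gs:=\lim_{N\to\infty}\E[L_N]=\sup_{\al\in\cA}\cE(\al).
\end{equation*}
\end{theorem}

We define $I(\gs):=0$ and, for $r>\gs$ and $s\ge0$,
\begin{equation}\label{e.I}
I(r):=\inf_{\al\in\cA}\frac{(r-\cE(\al))^2}{2V(\al)},
\qquad P(s):=\sup_{\al\in\cA}\Big\{\cE(\al)+\frac s2V(\al)\Big\}.
\end{equation}

\begin{theorem}[Large deviations without convexity]\label{t.ldp}
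For every $r\ge\gs$ and $s\ge0$,
\begin{equation*}
\lim_{N\to\infty}-\frac1N\log\P[L_N\ge r]=I(r),
\qquad\lim_{N\to\infty}\frac1N\log\E\big[e^{sNL_N}\big]=sP(s).
\end{equation*}
The function $I$ is convex, continuous and strictly increasing on $[\gs,\infty)$.
\end{theorem}

Let $\sS_0:=\{i:h_i=0\}$, and let $\sfd$ be the smallest total degree of a monomial of $\xi$ in the variables $(p_i)_{i\in\sS_0}$.

\begin{theorem}[The three exponents]\label{t.exp}
There exist $\kappa\in\{1,\frac65,2\}$ and $C<\infty$ such that, for every $r\in[\gs,\gs+1]$,
\begin{equation*}
C^{-1}(r-\gs)^\kappa\le I(r)\le C(r-\gs)^\kappa .
\end{equation*}
We have $\kappa=2$ if and only if $\sfd\le1$. We have $\kappa=1$ if $\sfd\ge3$, and also if $|\sS|=1$, $\sfd=2$ and $\xi'''(0)>0$.
\end{theorem}

The setting of \cite{CGKLM} is $|\sS|=1$, $N_1=N$, $\xi'(0)=0$. There, Theorem~\ref{t.ldp} shows that $I$ is the function $\Lambda^*$ of \cite[Theorem~1.2]{CGKLM}; the two formulas are related by the time change $t\mapsto\xi'(t)$. For $h=0$, \cite[Theorem~1.3]{CGKLM} states that $I(r)/(r-\gs)^2\to\infty$. Theorem~\ref{t.exp} improves this to $I(r)\ge c(r-\gs)^{6/5}$ for every mixture. The exponent is optimal, since it is attained by the SK model \cite{AL}, and also by the square bipartite model (Remark~\ref{r.bip}). With several species, a field need not make $I$ quadratic, as the example $\xi(p)=p_1p_2^2$ with $h_1\ne0=h_2$ shows. When $\sfd=2$, we do not decide in general between $\kappa=1$ and $\kappa=6/5$ from the coefficients of $\xi$, and we do not identify the prefactor.

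The proofs are organized as follows. In Section~\ref{s.one}, we show that the one-spin Parisi functional is convex in logarithmic coordinates, for every value of the field. The function $\xi$ has the same property. In Section~\ref{s.saddle}, we use these two facts to construct optimal martingales at positive temperature and to compute the free energy. In Section~\ref{s.ldp}, we prove Theorem~\ref{t.gs} and apply it to the covariance $p_0^k\xi(p)$, which has one more species. For large $k$, this model resembles exponentially many independent copies of $H_N$, so its typical maximum reveals the tail of $L_N$. Theorem~\ref{t.exp} is proved in Section~\ref{s.exp}.

We now discuss related works. The large deviations in \cite{CGKLM} come from a Parisi formula for fractional moments, in the line of \cite{Tal}; this formula requires the convexity of $\xi$. The exponent $6/5$ was predicted for the SK model in \cite{Kondor,PR}. Aronow and Lopatto \cite{AL} proved it for that model, including at zero temperature, using the description of the Parisi measure in \cite{Lop}. At fixed positive temperature and for one species, Pei \cite{Pei} showed that the rate is linear if the Parisi measure has an atom at zero. He also obtained the $6/5$ law, with its constant, when $\xi'''(0)=0$ and the support accumulates at zero. Theorem~\ref{t.exp} establishes such an alternative at zero temperature and for any number of species. It needs no prior information on the support.

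Martingale formulas for the free energy were introduced in \cite{Muninv}. Without convexity, the limit free energy was identified by Chen, Issa and Mourrat \cite{CIM} in zero field, and by Boursier and Mourrat \cite{BM} with external fields; see also \cite{CHI}. The formula in \cite{BM} is an optimization over martingales, obtained by fixing the magnetizations. Our Proposition~\ref{p.free} is a variant of it, and we claim no novelty for the identification of that limit. We give a different proof because we need this particular form, together with its optimizers.

\section{The one-spin problem}\label{s.one}

We start with three operations on martingales. We will often use that
\begin{equation}\label{e.cg}
\sfc_\al(g_\al(t))=t(1-g_\al(t))+\int_t^\infty(1-g_\al)
=\sfc_\al(0)-\int_0^tr\d g_\al(r).
\end{equation}

\begin{lemma}[Entropy bound, time change, truncation]\label{l.mart}
Let $\al\in\bmart$.
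\begin{enumerate}
\item For $T\ge0$, we have $\EE\int_T^\infty|\dot\al_t|\d t\le\big(2\log2\int_T^\infty(1-g_\al)\big)^{1/2}$.
\item For each increasing bi-Lipschitz bijection $\vartheta$ of $\R_+$, there is $\hat\al\in\bmart$ with $\hat\al_0=\al_0$, $\sfe(\hat\al)=\int\sqrt{\vartheta'}\,\EE[\dot\al]$ and $\sfc_{\hat\al}(p)=\int\vartheta'(1-g_\al\vee p)$.
\item For $T,\eta>0$, there is $\tilde\al\in\bmart$ with $\tilde\al_0=\al_0$ and
\begin{gather*}
\sfc_{\tilde\al}(p)\le\min\{\sfc_\al(p)+\eta,\ (T+\eta)(1-p)\},\\
|\sfe(\tilde\al)-\sfe(\al)|\le2\sqrt\eta+2\Big(\int_T^\infty(1-g_\al)\Big)^{1/2}.
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\frac{1+x}2\log(1+x)+\frac{1-x}2\log(1-x)$ has values in $[0,\log2]$ and second derivative $1/(1-x^2)$. For $\theta<1$, It\^o's formula thus gives $\EE\int\theta^2\dot\al^2/(1-\theta^2\al^2)\le2\log2$. We get (1) by applying Cauchy--Schwarz on a bounded interval and letting $\theta\to1$. For (2), we view $\al\circ\vartheta^{-1}$ as a martingale of the Brownian motion $\int_0^{\vartheta^{-1}(\cdot)}\sqrt{\vartheta'}\d W$. For (3), we keep $\al$ on $[0,T]$, and let $\tilde\al_{T+\eta}=\pm1$ according to whether $W_{T+\eta}-W_T$ exceeds a threshold, chosen so that the conditional mean at time $T$ is $\al_T$. We then apply (1) to both martingales.
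\end{proof}

Fix $\be>0$ and $h\in\R$. A \emph{path} is a bounded, nondecreasing, right-continuous function $q:[0,\be)\to\R_+$. Let $m(t)$ be the Lebesgue measure of $\{z:q(z)\le t\}$, and let $\Phi$ solve the Parisi equation
\begin{equation}\label{e.pde}
\dr_t\Phi+\tfrac12\big(\Phi_{xx}+m(t)(\Phi_x^2-1)\big)=0,\qquad
\Phi(t,x)=\be^{-1}\log(2\cosh\be x)\ \text{ for }t\ge\sup q.
\end{equation}
We set $u:=\Phi_x$, let $\mathrm dX_t=m(t)u(t,X_t)\d t+\mathrm dW_t$ with $X_0=h$, and define
\begin{equation*}
\al^q_t:=u(t,X_t),\qquad g:=g_{\al^q},\qquad p:=g\circ q,\qquad
\psi(q):=\int_0^\be q-2\Phi(0,h).
\end{equation*}
We recall some standard facts \cite{AC1,AC2,JT}. The function $u$ is odd in $x$, with $|u|<1$ and $u_x>0$, and its $x$-derivatives are bounded and continuous. Along a bounded sequence of paths converging almost everywhere, $\Phi$, $u$ and $g$ converge locally uniformly. Evaluated at $(t,X_t)$, we have
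\begin{equation}\label{e.ito}
\mathrm du=u_x\d W,\quad \mathrm du_x=-mu_x^2\d t+u_{xx}\d W,\quad
\mathrm du_{xx}=-3mu_xu_{xx}\d t+u_{xxx}\d W.
\end{equation}
With $A:=\EE[u_{xx}^2]$ and $B:=2\EE[u_x^3]$, it follows that
\begin{equation}\label{e.gder}
g'=\EE[u_x^2]>0,\qquad g''=A-mB,\qquad(\EE[u_x])'=-mg'.
\end{equation}
For $t\ge\sup q$, the process $e^{\be^2t/2}/\cosh(\be X_t)$ is a martingale. Hence $1-g(t)\le e^{-\be^2(t-\sup q)/2}$, and $\al^q\in\bmart$. Since $u_x=\be(1-u^2)$ for these $t$, \eqref{e.gder} and \eqref{e.cg} give
\begin{equation}\label{e.virial}
\sfe(\al^q)=\int_0^\infty tm(t)\d g(t)=\int_0^\be\sfc_{\al^q}(p(z))\d z.
\end{equation}

The next lemma is a version of the control representations of \cite{AC2,Muninv}.

\begin{lemma}[Variational representation]\label{l.var}
For every path $q$ and $\al\in\bmart$,
\begin{equation*}
\psi(q)\le\int_0^\be\big(\sfc_\al(g_\al(q))+q\,g_\al(q)\big)\d z-2\big(h\al_0+\sfe(\al)\big),
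\end{equation*}
with equality for $\al=\al^q$.
\end{lemma}

\begin{proof}
Let $Y_t:=h+\int_0^tm\al+W_t$. The drift of $\Phi(t,Y_t)$ is $\frac m2(1-u^2+2\al u)\le\frac m2(1+\al^2)$. For large $T$, we have $\Phi(T,Y_T)\ge\al_TY_T$, and therefore
\begin{equation*}
\Phi(0,h)\ge\EE[\al_TY_T]-\frac12\int_0^Tm(1+g_\al)=h\al_0+\EE[\al_TW_T]-\frac12\int_0^Tm(1-g_\al).
\end{equation*}
We let $T\to\infty$ and use \eqref{e.cg}. For $\al=\al^q$, we have $Y=X$, the bound on the drift is an equality, and $\EE[\Phi(T,X_T)-\al_TX_T]\to0$ because $g(T)\to1$.
\end{proof}

\begin{lemma}[Monotonicity]\label{l.mono}
The function $u(t,\cdot)$ is concave on $\R_+$. For paths taking finitely many values and each $t\ge0$, the following hold.
\begin{enumerate}
\item If $m\le\tilde m$, possibly with different values of $\be$, then $g(t)\le\tilde g(t)$.
\item The ratio $g(t)/h^2$ is nonincreasing in $|h|>0$.
\end{enumerate}
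\end{lemma}

\begin{proof}
By approximation, we may assume throughout that the paths take finitely many values. Let $b:=mu$ and $\mathcal L:=\dr_t+\frac12\dr_x^2+b\dr_x$. We use the minimum principle for backward equations on the half-line $x>0$. Since $\mathcal Lu_{xx}+3mu_xu_{xx}=0$ and $u_{xx}(t,0)=0$, we get $u_{xx}\le0$ there. Similarly, $\tilde u\ge u$ on this half-line, because
\begin{equation*}
(\mathcal L+m\tilde u_x)(\tilde u-u)=-(\tilde m-m)\tilde u\tilde u_x\le0.
\end{equation*}
Let $G(r,x):=\EE[u(t,X_t)^2\mid X_r=x]$ for $r\le t$. This function is even, $\mathcal LG=0$ and $(\mathcal L+b_x)G_x=0$, so $G_x\ge0$ for $x>0$. Hence $\tilde{\mathcal L}G=(\tilde b-b)G_x\ge0$ on $\R$, and $g(t)=G(0,h)\le\EE[u(t,\tilde X_t)^2]\le\tilde g(t)$.

For (2), we show that $Z:=2G-xG_x$ is nonnegative. For $x>0$, concavity gives $u\ge xu_x$. Thus $Z(t,\cdot)=2u(u-xu_x)\ge0$, and a direct calculation yields
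\begin{equation*}
\mathcal LZ-x^{-1}Z_x=-\big(x^{-1}+b-xb_x\big)G_x\le0.
\end{equation*}
The minimum principle on $x>\eps$ gives $Z\ge-\eps\|G_x\|_\infty$, and we let $\eps\to0$.
\end{proof}

For $h=0$, the convexity of $\psi$ is proved in \cite{CIM} by diagonal dominance of the Hessian, using a monotonicity property from \cite{Pan05}. Convexity fails for large $|h|$, but the same strategy works in logarithmic coordinates.

\begin{proposition}[Convexity in logarithmic coordinates]\label{p.log}
For all paths $q,q'$, with the convention that the integrand vanishes where $q=0$,
\begin{equation*}
\psi(q')\ge\psi(q)+\int_0^\be pq\log(q'/q)\d z.
\end{equation*}
\end{proposition}

\begin{proof}
Consider paths with values $0<q_1<\dots<q_n$ on fixed intervals of lengths $w_l$. By the Cole--Hopf formula, $\psi$ is smooth in $(q_l)$. By Lemma~\ref{l.var} and \eqref{e.cg}, $\dr_{q_l}\psi=w_lp_l$ with $p_l=g(q_l)$. In the variables $x_l=\log q_l$, whose domain is convex, the Hessian is the symmetric matrix $\dr_{x_k}(w_lq_lp_l)$. Increasing $q_k$ decreases $m$, so the off-diagonal entries are nonpositive by Lemma~\ref{l.mono}(1).

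Let $\theta\ge1$. Under the rescaling $(t,x)\mapsto(\theta^2t,\theta x)$, the problem with path $\theta^2q$ and field $h$ becomes the problem with data $(\theta m,h/\theta)$. Displaying the data as subscripts, Lemma~\ref{l.mono} gives
\begin{equation*}
p_l(\theta^2q)=g_{\theta m,h/\theta}(q_l)\ge g_{m,h/\theta}(q_l)\ge\theta^{-2}p_l(q).
\end{equation*}
So the row sums of the Hessian are nonnegative, and the Hessian is positive semidefinite. This proves the claim for such paths. In general, we approximate $q$ and $q'+\eps$ by paths of this form on a common partition, and then let $\eps\downarrow0$.
\end{proof}

\section{Un-inverted formula at positive temperature}\label{s.saddle}

From now on, a path is a tuple $q=(q_i)_{i\in\sS}$. The objects of Section~\ref{s.one} built from $(q_i,h_i)$ carry the index $i$, and $\al^q:=(\al^{q_i})_i$. We write $T_i:=\dr_i\xi(\1)/\lam_i>0$, and $|\cdot|$ for the supremum norm on $\R^\sS$. For $\al\in\bmart^\sS$, let
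\begin{equation*}
\Delta_\al(p):=\cC_\al(p)+\xi(p)-\xi(\1),\qquad D(\al):=\max_{[0,1]^\sS}\Delta_\al,\qquad M(\al):=V(\al)+D(\al).
\end{equation*}
Since $\Delta_\al(\1)=0$ and $\Delta_\al(0)=-V(\al)$, we have $D\ge0$, $M\ge0$ and $\cA=\{D=0\}$. For $0\le s\le\be-1$, we define
\begin{equation*}
\cP_{\be,s}:=\cE+\frac s2V-\frac{\be-s}2D=\cP_{\be,0}+\frac s2M,
\qquad P_\be(s):=\sup_{\bmart^\sS}\cP_{\be,s}\ge P(s).
\end{equation*}
Lemma~\ref{l.mart}(1) gives $|\cE|\le C(1+\sqrt D)$. Comparing with the martingale $\1$, we see that any maximizer of $\cP_{\be,s}$ satisfies
\begin{equation}\label{e.apriori}
D(\al)\le C(1+s)/(\be-s).
\end{equation}

We say that $q$ is \emph{critical at} $z$ if
\begin{equation}\label{e.crit}
\lam_iq_i(z)=\dr_i\xi(p(z))\qquad\text{for every }i\in\sS.
\end{equation}
We call $q$ an \emph{$s$-saddle} if $q=0$ on $[0,s)$ and if, at every $z\in[s,\be)$, it is critical and $\Delta_{\al^q}(p(z))=D(\al^q)$.

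Applying $\log x\le x-1$ to each monomial of $\xi$, we get, for $p,p'\in[0,1]^\sS$,
\begin{equation}\label{e.xilog}
\sum_ip_i\dr_i\xi(p)\log(p_i'/p_i)\le\xi(p')-\xi(p),
\end{equation}
where terms with $p_i\dr_i\xi(p)=0$ are omitted.

\begin{lemma}[Comparison]\label{l.comp}
If $q$ is critical at almost every $z\ge s$, then for every $\al\in\bmart^\sS$,
\begin{equation*}
2\cP_{\be,s}(\al)\le2\cE(\al^q)+sV(\al^q)-\int_s^\be\Delta_{\al^q}(p)\d z+\int_0^s\sum_i\lam_iq_i\d z.
\end{equation*}
In particular, if $q$ is an $s$-saddle, then $\al^q$ maximizes $\cP_{\be,s}$.
\end{lemma}

\begin{proof}
Let $y_i:=p_iq_i$. Define the nondecreasing function $q_i'$ by $q_i'g_{\al^i}(q_i')=y_i$, with $q_i'=0$ where $y_i=0$, and set $p_i':=g_{\al^i}(q_i')$. We apply Proposition~\ref{p.log} to $q_i,q_i'$, and Lemma~\ref{l.var} to both of its sides. This gives
\begin{equation*}
2\cE(\al)-2\cE(\al^q)\le\int_0^\be\Big(\cC_\al(p')-\cC_{\al^q}(p)+\sum_i\lam_iy_i\log\frac{p'_i}{p_i}\Big)\d z.
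\end{equation*}
For $z\ge s$, by \eqref{e.crit} and \eqref{e.xilog}, the integrand is at most $\Delta_\al(p')-\Delta_{\al^q}(p)\le D(\al)-\Delta_{\al^q}(p)$. For $z<s$, we use $\cC_\al(p')\le\cC_\al(0)$, the bound $\cC_{\al^q}(p)\ge\cC_{\al^q}(0)-\sum\lam_iy_i$ from \eqref{e.cg}, and $y_i(1-\log p_i)\le q_i$. The integrand is then at most $V(\al^q)-V(\al)+\sum\lam_iq_i$.
\end{proof}

Given a path $q$ and $t\in\R_+^\sS$, we write $g(t):=(g_i(t_i))_i$ and
\begin{equation}\label{e.Theta}
\Theta(t):=\xi(g(t))-\sum_i\lam_i\int_0^{t_i}r\d g_i(r)=\Delta_{\al^q}(g(t))+V(\al^q).
\end{equation}

\begin{lemma}[Existence of saddles]\label{l.exist}
For every $s\in[0,\be-1]$, there is an $s$-saddle.
\end{lemma}

\begin{proof}
For any path, $\dr_i\Theta(t)=g_i'(t_i)(\dr_i\xi(g(t))-\lam_it_i)$. Hence $\Theta$ attains its maximum, and all maximizers lie in $\prod_i[0,T_i]$. They satisfy $\lam_it_i=\dr_i\xi(g(t))$; when $t_i=0$, this follows from $\dr_i\Theta\le0\le\dr_i\xi$. Moreover, $\Delta_{\al^q}$ is nondecreasing in $p_i\in[0,g_i(0)]$, and $g_i$ has range $[g_i(0),1)$. Therefore $\max\Theta=M(\al^q)$.

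To a probability measure $\nu$ on $\prod_i[0,T_i]$, we associate the path $q^\nu$ that vanishes on $[0,s)$ and is given on $[s,\be)$ by the rescaled quantile functions of the marginals of $\nu$. The corresponding function $\Theta_\nu(t)$ is continuous in $(\nu,t)$. We map $\nu$ to the set of probability measures carried by the maximizers of $\Theta_\nu$. By the Kakutani--Fan--Glicksberg theorem, this map has a fixed point $\nu$. Among couplings with given marginals, the monotone one maximizes the integral of any product of nonnegative nondecreasing functions of the coordinates. So the average of $\Theta_\nu(q^\nu(z))$ over $[s,\be)$ is at least $\int\Theta_\nu\d\nu=\max\Theta_\nu$. By right-continuity, $q^\nu(z)$ is a maximizer for every $z\ge s$.
\end{proof}

We now relate these objects to the free energy $F_N:=(\be N)^{-1}\E\log\sum_\sigma e^{\be H_N(\sigma)}$; compare with \cite{BM}.

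\begin{proposition}[Limit free energy]\label{p.free}
For $\be\ge1$, we have $\lim_NF_N=P_\be(0)$.
\end{proposition}

By Gaussian interpolation, changing $N$ and the $N_i$ by at most $\eps N$ changes $F_N$ by $O(\eps)$. The quantity $P_\be(0)$ is continuous in $(\lam_i)$, by \eqref{e.apriori}. In the rest of this section, we may thus assume that the $\lam_i$ are rational and that $N_i=\lam_iN$. We write $[a,b]:=\sum_i\lam_i\int_0^\be a_ib_i$, and define $J(q)$ by
\begin{equation*}
2J(q):=\be\xi(\1)-\sum_i\lam_i\psi_i(q_i)+[p,q]-\int_0^\be\xi(p)
=2\cE(\al^q)-\int_0^\be\Delta_{\al^q}(p).
\end{equation*}
The second equality is Lemma~\ref{l.var}. A path is \emph{critical} if \eqref{e.crit} holds almost everywhere.

\begin{proposition}[{\cite[Theorem~A.3]{CIM}}]\label{p.cavity}
There is a critical path $q$ such that $\liminf_NF_N\ge J(q)$.
\end{proposition}

The result in \cite{CIM} has the opposite sign convention, and concerns vector spins whose reference measure may be biased. To apply it, one groups the spins into identical blocks. The covariance then involves only the diagonal of the overlap matrix. Critical paths are therefore diagonal and constant within each species, and the one-block functional splits into a sum of the $\psi_i$.

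For the converse bound, we use Mourrat's idea \cite{M21,M23} of obtaining synchronization at a contact point, here with a logarithmic test function.

\begin{lemma}[Upper bound]\label{l.upper}
For every critical path $q^*$, $\limsup_NF_N\le J(q^*)$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We enrich the model. Fix $n\ge2$. Let $\cK$ be the set of paths such that each $q_i$ takes values $0<q_{i,1}\le\dots\le q_{i,n}$ on the $n$ consecutive cells of length $\be/n$. Let $(v_\gamma)$ be the weights of a Poisson--Dirichlet cascade with parameters $\frac1n,\dots,\frac{n-1}n$. For two leaves, let $\ell\in\{1,\dots,n\}$ be one plus the depth of their last common ancestor. Let $(\phi_j)$ enumerate the functions $(a_0\ell/n+\sum_ia_iR_i)^k$, with $k\ge1$ and nonnegative rational coefficients of sum at most $1$. We take independent centered Gaussian fields $Z_{i,k}(\gamma)$ and $G_j(\sigma,\gamma)$ with covariances $q_{i,\ell}$ and $\phi_j$. With $\omega:=N^{3/8}$, we set
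\begin{gather*}
\cF:=\log\sum_{\sigma,\gamma}v_\gamma\exp\Big(\be\sqrt tH_N'(\sigma)+\be\sum_{i,k}(h_i+Z_{i,k}(\gamma))\sigma_k^i+\omega\sum_{j\le\log N}x_jG_j(\sigma,\gamma)\Big),\\
f_N(t,q,x):=\frac2{\be N}\E\cF-\be\sum_i\lam_iq_{i,n}+\be(1-t)\xi(\1).
\end{gather*}
Let $\langle\cdot\rangle$ be the Gibbs average. By the standard properties of cascades \cite[Chapters~2 and~4]{Pan}, $\ell$ is uniformly distributed under $\E\langle\cdot\rangle$, and $f_N(0,q,0)=\be\xi(\1)-\sum\lam_i\psi_i(q_i)$. Also, $f_N(1,0,0)=2F_N$. Gaussian integration by parts gives
\begin{equation*}
\dr_tf_N=-\be\E\langle\xi(R)\rangle,\qquad
\dr_{q_{i,l}}f_N=-\be\lam_i\E\langle R_i\1_{\{\ell=l\}}\rangle,\qquad
\dr_{x_j}\E\cF=\theta_j\omega^2x_j,
\end{equation*}
with $\theta_j\in[0,2]$. For $y\in\R_+^\sS$, let
\begin{equation*}
K(y):=\inf_{p\in(0,1]^\sS}\Big\{\xi(p)+\sum_i\lam_iy_i\log(y_i/p_i)\Big\}.
\end{equation*}
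Now fix $y\in\cK$, $t_0<1$ and $\eps>0$, and put $\bar K:=\int_0^\be K(y)$. We maximize
\begin{equation*}
U_N:=f_N+(1-t)[y,\log q]+\int_0^t\big(\bar K+[y,1]\log(1-r)-\eps\big)\d r-\frac{8\omega^2}{\be N}\sum_j(x_j-1)^2
\end{equation*}
over $t\in[0,t_0]$, $q\in\cK$ and real $(x_j)$. By \eqref{e.pde}, $\Phi_i(0,h_i)\le C(1+\sqrt{q_{i,n}})$, so $\psi_i$ grows linearly on $\cK$. Hence the maximum is attained, with $q$ in a compact subset of $\cK$ that does not depend on $N$.

\smallskip\noindent\emph{Step 2.} We show that the overlaps synchronize at the maximizer. The first-order condition in $x_j$ gives $x_j\in[1,4/3]$. By maximality, the second difference of $\E\cF$ in $x_j$ with step $\delta$ is at most $8\omega^2\delta^2$. In particular, $\E\langle(G_j-\langle G_j\rangle)^2\rangle\le8$. The convexity of $\cF$ in $x_j$ and the usual concentration bound $\E|\cF-\E\cF|\le C\sqrt N$ also give
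\begin{equation*}
\omega\,\E\big|\langle G_j\rangle-\E\langle G_j\rangle\big|\le8\omega^2\delta+C\sqrt N/\delta\qquad(0<\delta\le1).
\end{equation*}
Taking $\delta=N^{-1/8}$, we find that $\E\langle|G_j-\E\langle G_j\rangle|\rangle=o(\omega)$. Every subsequential limit of the overlap arrays therefore satisfies the Ghirlanda--Guerra identities for all the $\phi_j$; see \cite[Section~3.2]{Pan}. Under these identities, the $R_i$ are nonnegative, and the $R_i$ and $\ell/n$ are nondecreasing functions of their sum \cite{Panmulti}. So the limit law of $(R,\ell)$ is that of $(\pi(z),\lceil nz/\be\rceil)$, where $z$ is uniform on $[0,\be)$ and $\pi$ is a $[0,1]^\sS$-valued path.

\smallskip\noindent\emph{Step 3.} We show that the maximizer has $t=0$ for large $N$. Otherwise, we pass to a subsequence with $t>0$ along which $(t,q)$ and the overlap laws converge. Let $\bar\pi$ be the average of $\pi$ on each cell, and let $\hat p:=(1-t)y/q$. The first-order conditions in $q$ give
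\begin{equation}\label{e.major}
\sum_{k\ge l}(\bar\pi_{i,k}-\hat p_{i,k})\ge0,\qquad\text{with equality if $l=1$ or $q_{i,l-1}<q_{i,l}$.}
\end{equation}
If $q_{i,l}<q_{i,l+1}$, this implies $\hat p_{i,l}\le\bar\pi_{i,l}\le\bar\pi_{i,l+1}\le\hat p_{i,l+1}$. If $q_{i,l}=q_{i,l+1}$, then $\hat p_{i,l}\le\hat p_{i,l+1}$ because $y$ is nondecreasing. Thus $\hat p$ is nondecreasing, and $\hat p_{i,n}\le\bar\pi_{i,n}\le1$. It follows that
\begin{equation*}
\int\xi(\pi)\ge\int\xi(\bar\pi)\ge\int\xi(\hat p).
\end{equation*}
The first inequality is Chebyshev's association inequality on each cell. For the second, we differentiate along the segment from $\hat p$ to $\bar\pi$, and sum by parts using \eqref{e.major} and the monotonicity of $\dr_i\xi$. The condition $\dr_tU_N\ge0$ now yields the contradiction
\begin{equation*}
\bar K-\eps\ge\int\xi(\hat p)+[y,\log(y/\hat p)]\ge\bar K.
\end{equation*}

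\smallskip\noindent\emph{Step 4.} We compare the maximum of $U_N$ with its value at $t=t_0$, $q\equiv1-t_0$, $x_j\equiv1$. Letting $N\to\infty$, then $t_0\to1$ and $\eps\to0$, we obtain
\begin{equation*}
2\limsup_NF_N\le\be\xi(\1)+[y,1]-\int_0^\be K(y)+\sup_{q\in\cK}\Big\{[y,\log q]-\sum_i\lam_i\psi_i(q_i)\Big\}.
\end{equation*}
Take a bounded sequence $q^n\in\cK$ converging to $q^*$ almost everywhere as $n\to\infty$, and choose $y=p^nq^n$. By Proposition~\ref{p.log}, the supremum is attained at $q^n$. The function $K(y)-\sum\lam_iy_i\log y_i$ is nonnegative, concave and nondecreasing, hence lower semicontinuous. Finally, \eqref{e.crit} and \eqref{e.xilog} give $K(p^*q^*)\ge\xi(p^*)+\sum\lam_ip_i^*q_i^*\log q_i^*$. We conclude by letting $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.free}]
By Lemma~\ref{l.comp}, $P_\be(0)\le J(q)$ for every critical path, with equality for a $0$-saddle. It remains to apply Proposition~\ref{p.cavity} and Lemmas~\ref{l.exist} and~\ref{l.upper}.
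\end{proof}

\section{Derivation of the large-deviation principle}\label{s.ldp}

\subsection{The zero-temperature limit}
Since every variable appears in $\xi$,
\begin{equation}\label{e.gap}
\xi(\1)-\xi(p)\ge c|\1-p|\qquad\text{for }p\in[0,1]^\sS.
\end{equation}

\begin{lemma}[Restoring admissibility]\label{l.repair}
If $0<\eta\le1$ and $D(\al)\le\eta^2$, then there is $\hat\al\in\cA$ with $\cE(\hat\al)\ge\cE(\al)-C\sqrt\eta$ and $V(\hat\al)\ge V(\al)-C\eta$.
\end{lemma}

\begin{proof}
Evaluating $\Delta_\al$ at $p_i=1-\eta$, with all other coordinates equal to $1$, we get
\begin{equation*}
\int_0^\infty\min(1-g_{\al^i},\eta)\le T_i\eta+\eta^2/\lam_i.
\end{equation*}
This implies $\int_{T_i}^\infty(1-g_{\al^i})\le C\eta$. Indeed, this is immediate if $1-g_{\al^i}(T_i)<\eta$. Otherwise, the interval $[0,T_i]$ contributes exactly $T_i\eta$, and we use $\min(x,\eta)\ge\eta x$ for $x\in[0,1]$.

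Let $\tilde\al^i$ be given by Lemma~\ref{l.mart}(3) with $T=T_i$, and let $\delta:=|\1-p|$. Using $\xi(\1)-\xi(p)\ge\sum\lam_iT_i(1-p_i)-C\delta^2$ and \eqref{e.gap}, we find
\begin{equation*}
\cC_{\tilde\al}(p)\le\xi(\1)-\xi(p)+C\min(\eta,\eta\delta+\delta^2)\le(1+C'\sqrt\eta)(\xi(\1)-\xi(p)).
\end{equation*}
We then apply Lemma~\ref{l.mart}(2) with $\vartheta(t)=t/(1+C'\sqrt\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.gs}]
By \eqref{e.apriori} and Lemma~\ref{l.repair},
\begin{equation}\label{e.Plim}
\lim_{\be\to\infty}P_\be(s)=P(s)\qquad\text{for every }s\ge0.
\end{equation}
Since $|\E L_N-F_N|\le C/\be$, Proposition~\ref{p.free} gives $\E L_N\to P(0)$.
\end{proof}

\begin{lemma}[Duality]\label{l.dual}
For $r\ge\gs$, we have $I(r)=\sup_{s\ge0}s(r-P(s))$.
\end{lemma}

\begin{proof}
We may assume that $r>\gs$. Call the right side $\Lambda^*(r)$. For $\al\in\cA$, the quotient in \eqref{e.I} is $\sup_{s\ge0}\{s(r-\cE(\al))-\frac{s^2}2V(\al)\}$, so $I\ge\Lambda^*$.

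Conversely, fix $\bar s>0$ and take $\be\ge\bar s+1$. We repeat the fixed-point argument of Lemma~\ref{l.exist} on pairs $(\nu,s)$. The second coordinate is sent to the set of maximizers on $[0,\bar s]$ of $s'\mapsto s'(r-\cP_{\be,s'}(\al^{q^\nu}))$. This function is concave since $M\ge0$. It depends continuously on $(\nu,s)$, by Lemma~\ref{l.var} and the exponential decay of $1-g_i$. We obtain $s$ and an $s$-saddle $q$ with
\begin{equation*}
\max_{s'\le\bar s}s'\big(r-\cP_{\be,s'}(\al^q)\big)=s(r-P_\be(s))\le\Lambda^*(r).
\end{equation*}
By \eqref{e.apriori} and Lemma~\ref{l.repair}, there is $\hat\al\in\cA$ such that, as $\be\to\infty$,
\begin{equation*}
\max_{s'\le\bar s}\Big\{s'(r-\cE(\hat\al))-\frac{s'^2}2V(\hat\al)\Big\}\le\Lambda^*(r)+o(1).
\end{equation*}
The left side is at least $\min\{I(r),\bar s(r-\gs)/2\}$. We let $\be\to\infty$, then $\bar s\to\infty$.
\end{proof}

The function $P$ is convex, with
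\begin{equation}\label{e.Pbounds}
\max\{\gs,\ s\xi(\1)/2-C\}\le P(s)\le\gs+s\xi(\1)/2.
\end{equation}
By Lemma~\ref{l.dual}, $I$ is therefore convex, continuous and strictly increasing on $[\gs,\infty)$.

\subsection{Independent copies as an additional species}
Fix $a>0$ and an integer $k\ge1$. We add a species $0$ with $h_0=0$, $\lam_0=a/\log2$ and $N_0=\lfloor\lam_0N\rfloor$, and consider the covariance function $p_0^k\xi(p)$. Let $L_N^{(k)}$ be the normalized maximum of this model, and let $\gs_k:=\lim_N\E L_N^{(k)}$. The construction is suggested by Derrida's derivation of the random energy model as a limit of $k$-spin models \cite{Derrida}.

\begin{lemma}\label{l.rem}
We have $\gs_k\le E(a)$ and $\lim_k\gs_k=E(a)$, where
\begin{equation*}
E(a):=\sup_{\al\in\cA}\big\{\cE(\al)+\sqrt{2aV(\al)}\big\}.
\end{equation*}
\end{lemma}

\begin{proof}
We use Theorem~\ref{t.gs}. Let $(\al^0,\al)$ be admissible for the enlarged model. Taking $p_0=1$ shows that $\al\in\cA$, and taking $(p_0,p)=0$ gives $\lam_0\sfc_{\al^0}(0)\le V(\al)$. By Lemma~\ref{l.mart}(1), $\lam_0\sfe(\al^0)\le\sqrt{2aV(\al)}$. Hence $\gs_k\le E(a)$.

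For the converse, we note that Lemma~\ref{l.mart}(1) is sharp. Indeed, for $h=0$ and $q\equiv0$, \eqref{e.virial} and Lemma~\ref{l.var} give $\sfe(\al^q)=\be\sfc_{\al^q}(0)=2\be^{-1}\log2$. Let $\al\in\cA$, $V:=V(\al)$ and $\eps\in(0,1)$. By truncating this martingale and rescaling time, we find $\al^0$ and $T<\infty$ with
\begin{equation*}
\lam_0\sfe(\al^0)\ge(1-\eps)\sqrt{2aV},\qquad
\lam_0\sfc_{\al^0}(p_0)\le V\min\{1-\eps,\ T(1-p_0)\}.
\end{equation*}
(If $V=0$, we take $\al^0\equiv1$.) For $k\ge T/\eps$, the last bound is at most $(1-p_0^k)V$. Moreover,
\begin{equation*}
\cC_\al(p)\le\xi(\1)-\max\{V,\xi(p)\}\le\xi(\1)-(1-p_0^k)V-p_0^k\xi(p).
\end{equation*}
So $(\al^0,\al)$ is admissible for all large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.ldp}]
Let $r>\gs$. All the normalized maxima below concentrate around their means, by Gaussian concentration.

\smallskip\noindent\emph{Lower bound.} If $a>I(r)$, then $E(a)>r$, so $\P[L_N^{(k)}\ge r]\to1$ for some $k$. For each fixed configuration of species $0$, the enlarged Hamiltonian has the law of $H_N$. A union bound gives $e^{aN}\P[L_N\ge r]\ge1-o(1)$.

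\smallskip\noindent\emph{Upper bound.} Let $0<a'<a<I(r)$ and $\theta:=\sqrt{a/I(r)}$. For $\al\in\cA$, we have $\sqrt{2aV(\al)}\le\theta(r-\cE(\al))$, so $E(a)\le\theta r+(1-\theta)\gs<r$. A greedy choice produces $\delta>0$ and, for large $N$, a set of $n_N:=\lceil e^{a'N}\rceil$ configurations of species $0$ with pairwise overlaps in $[-1+\delta,1-\delta]$. We restrict the enlarged model to this set. Its covariance then differs from that of $n_N$ independent copies of $H_N$ by at most $N\xi(\1)(1-\delta)^k$, and the means agree. By Gaussian interpolation, the expected normalized maxima differ by at most $C\inf_{b>0}\{b^{-1}+b(1-\delta)^k\}$. This is smaller than $r-E(a)$ for large $k$. Since $\gs_k\le E(a)$, we deduce that $(1-\P[L_N\ge r])^{n_N}\to1$. Hence $\P[L_N\ge r]\le e^{-a'N}$ for large $N$.

\smallskip
This proves the first limit for $r>\gs$, and the continuity of $I$ gives it for $r=\gs$. As $I$ is strictly increasing, $L_N\vee\gs$ satisfies a large-deviation principle with rate $I$. By Varadhan's lemma and the Gaussian tail bound, $N^{-1}\log\E e^{sN(L_N\vee\gs)}$ converges to $\sup_{r\ge\gs}\{sr-I(r)\}$. This equals $sP(s)$, by Lemma~\ref{l.dual} and the convexity of $s\mapsto sP(s)$. Jensen's inequality allows us to replace $L_N\vee\gs$ by $L_N$.
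\end{proof}

\begin{remark}[The square bipartite model]\label{r.bip}
Take $\xi(p)=p_1p_2$, $\lam_1=\lam_2=1/2$ and $h_1=h_2=h$. Let $q$ be an $s$-saddle of the SK model $\xi(p)=p^2$, $\lam=1$, with field $h$. Since $p_1p_2\le(p_1^2+p_2^2)/2$, the pair $(q,q)$ is an $s$-saddle of the bipartite model. By Lemma~\ref{l.comp}, \eqref{e.Plim} and Lemma~\ref{l.dual}, the two models have the same rate function.
\end{remark}

\section{Behavior near the minimum}\label{s.exp}

By Lemma~\ref{l.dual}, it remains to find the order of $P(s)-\gs$ as $s\downarrow0$. In this section, $s\in[0,1]$ and $\be\ge2$, and the constants $c,C>0$ depend only on $\xi$, $(\lam_i)$ and $(h_i)$.

\subsection{Uniform estimates}

\begin{lemma}\label{l.unif}
For every $s$-saddle and $i\in\sS$, we have
\begin{equation}\label{e.intux}
\int_0^{q_i(s)}\|\dr_xu_i(t,\cdot)\|_\infty\d t\le Cq_i(s),
\end{equation}
and the following hold on $[0,T_i/2]$.
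\begin{enumerate}
\item The functions $m_i$, $\dr_xu_i$, $g_i'$, $A_i$, $B_i$ are bounded by $C$; the functions $A_i,B_i$ are $C$-Lipschitz; and $g_i',B_i\ge c$.
\item If $i\notin\sS_0$, then $g_i(0)\ge c$.
\item If $i\in\sS_0$, then $g_i(0)=A_i(0)=0$ and $A_i(t)\ge ct$. Moreover, $A_i'\ge c$ almost everywhere on $[0,c]$.
\end{enumerate}
In particular, $cq_i\le p_i\le Cq_i$ for $i\in\sS_0$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We prove the upper bounds. For $z\ge s$, we have $\Delta_{\al^q}(p(z))\ge0$. By \eqref{e.gap} and \eqref{e.crit}, it follows that $\cC_{\al^q}(p(z))\ge c(T_i-q_i(z))\ge0$. By \eqref{e.virial}, Lemma~\ref{l.mart}(1) and \eqref{e.apriori}, the integral of the left side is bounded. Thus $m_i\le C$ on $[0,7T_i/8]$. We now drop the index $i$. If $m\le K$ on $[t,t')\subseteq[0,T]$, then Duhamel's formula for $\dr_tu+\frac12u_{xx}=-muu_x$ gives
\begin{equation*}
\|u_x(t,\cdot)\|_\infty\le(t'-t)^{-1/2}+K\int_t^{t'}(r-t)^{-1/2}\|u_x(r,\cdot)\|_\infty\d r.
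\end{equation*}
Iterating, we get $\|u_x(t,\cdot)\|_\infty\le C_K(t'-t)^{-1/2}$. The same argument for the differentiated equations bounds each $x$-derivative of $u$ on $[0,3T/4]\times\R$. With \eqref{e.ito}, this gives the upper and Lipschitz bounds in (1), and also \eqref{e.intux} when $q(s)\le T/2$. When $q(s)>T/2$, we take $t'=q(s)$ and $K=1$.

\smallskip\noindent\emph{Step 2.} We show that
\begin{equation}\label{e.hopf}
-u_{xx}(t,x)\ge cx\qquad\text{for }t\le T/2,\quad0\le x\le|h|+3.
\end{equation}
By comparison in \eqref{e.pde}, $\Phi(t,x)\ge|x|$ and $\Phi(t,0)\le C$. Hence $x(1-u(t,x))\le\int_0^x(1-u)\le C$, and $u(t,K)\ge1/2$ for some constant $K$. Let $t':=5T/8$. By concavity, $u_x(t',0)\ge1/(2K)$ and $u_x(t',4K)\le1/(4K)$. So $-u_{xx}(t',\cdot)$ is at least $1/(16K^2)$ at some point of $[0,4K]$. This function is Lipschitz and vanishes at $0$. It is thus at least $c$ on an interval $\mathcal I\subseteq[c,C]$ of length $c$.

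By \eqref{e.ito}, $-u_{xx}(t,X_t)$ is a nonnegative supermartingale until $X$ leaves $(0,\infty)$. Start $X$ from $x$ at time $t$. Its drift is nonnegative on $\R_+$, so with probability at least $cx$ it reaches $|h|+3$ before $0$ and within time $T/16$. From there, by Girsanov's theorem, it stays positive and is in $\mathcal I$ at time $t'$ with probability at least $c$. This proves \eqref{e.hopf}.

\smallskip\noindent\emph{Step 3.} From \eqref{e.hopf} and $u_x>0$, we get $u_x\ge c$ for $|x|\le|h|+2$, and $u_{xxx}(t,0)\le-c$. As $X$ has bounded drift, this gives the lower bounds in (1) and (2). If $h=0$, then $A(t)\ge c\,\EE[X_t^2\1_{\{|X_t|\le1\}}]\ge ct$. Finally, by \eqref{e.ito}, $A'=\EE[u_{xxx}^2]-6m\EE[u_xu_{xx}^2]\ge c-C\sqrt t$.
\end{proof}

We write $\xi=\sum_{k\ge\sfd}\xi_k$, where $\xi_k$ is homogeneous of degree $k$ in $(p_i)_{i\in\sS_0}$. With $\tau_i:=g_i^{-1}$, the function \eqref{e.Theta} becomes, in the variable $p=g(t)$,
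\begin{equation*}
\hat\Theta(p):=\xi(p)-\sum_i\lam_i\int_{g_i(0)}^{p_i}\tau_i .
\end{equation*}

\subsection{Bounds on \texorpdfstring{$P$}{P}}

\begin{proposition}[Fifth-order upper bound]\label{p.fifth}
If $\sfd\ge2$, then $P(s)\le\gs+Cs^5$.
\end{proposition}

\begin{proof}
Take an $s$-saddle, with martingale $\al$. Since $P_\be(s)\le P_\be(0)+\frac s2M(\al)$, it suffices by \eqref{e.Plim} to show that $M(\al)\le Cs^4$. In this proof, $q_i$ and $p_i$ denote the values at $z=s$, and $i$ ranges over $\sS_0$. On $[0,q_i)$, we have $m_i=s$, so $(\log g_i')'\ge A_i/g_i'-2s\|\dr_xu_i\|_\infty$. By Lemma~\ref{l.unif},
\begin{equation*}
g_i'(t)\le e^{Csq_i}g_i'(t')\ \text{ for }t\le t'\le q_i,\qquad
g_i'(t)\le e^{Csq_i-cq_i^2}g_i'(q_i)\ \text{ for }t\le q_i/4.
\end{equation*}
For the second bound, we integrated $A_i/g_i'$ over $[q_i/4,q_i/2]$. Consequently,
\begin{gather}
p_i/g_i'(q_i)-q_i\le Csq_i^2-cq_i^3,\label{e.b1}\\
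\frac{p_iq_i}2-\int_0^{q_i}t\d g_i(t)=\int_0^{q_i/2}\Big(\frac{q_i}2-t\Big)\big(g_i'(t)-g_i'(q_i-t)\big)\d t\le Csq_i^3.\label{e.b2}
\end{gather}
The point $p$ maximizes $\hat\Theta$. The second-order condition under dilation of the coordinates in $\sS_0$, together with $\sfd\ge2$ and \eqref{e.crit}, gives
\begin{equation*}
\sum_i\frac{\lam_ip_i^2}{g_i'(q_i)}\ge\sum_kk(k-1)\xi_k(p)\ge\sum_kk\xi_k(p)=\sum_i\lam_ip_iq_i\ge2\xi(p).
\end{equation*}
Since $p_i$ and $q_i$ are comparable, this and \eqref{e.b1} force $\max_iq_i\le Cs$. By \eqref{e.b2},
\begin{equation*}
M(\al)=\hat\Theta(p)\le\sum_i\lam_i\Big(\frac{p_iq_i}2-\int_0^{q_i}t\d g_i(t)\Big)\le Cs^4.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}[Gain from a time change]\label{l.gain}
Suppose that a $0$-saddle satisfies $m_i(\ell)\le s/2$ for some $i$ and $\ell\le T_i/2$. Then $P_\be(s)\ge P_\be(0)+cs^2\ell^3$.
\end{lemma}

\begin{proof}
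Let $\chi(t):=\min(t,\ell-t)_+$ and $\eps\in(0,1/2]$. We apply Lemma~\ref{l.mart}(2) to the $i$-th component of $\al^q$, with $\vartheta(t)=t-\eps\chi(t)$. Its cost $\sfc(p)$ decreases by $\eps\int\chi\d(g_i\vee p)$. So $D$ does not increase, and $V$ increases by $\lam_i\eps\int\chi\d g_i$. By \eqref{e.gder}, its energy $\sfe$ changes by
\begin{equation*}
\int\big(\sqrt{1-\eps\chi'}-1\big)\EE[\dr_xu_i]\d t\ge-\frac\eps2\int\chi m_i\d g_i-C\eps^2\ell.
\end{equation*}
Thus $\cP_{\be,s}$ increases by at least $c\eps s\ell^2-C\eps^2\ell$. We have $\cP_{\be,s}(\al^q)\ge P_\be(0)$, and we take $\eps$ to be a small multiple of $s\ell$.
\end{proof}

\begin{proposition}[Dichotomy]\label{p.dich}
Let $\sfd\ge2$. Either $P(s)=\gs$ for some $s>0$, or $P(s)\ge\gs+cs^5$ for all small $s$. The first alternative holds if $\sfd\ge3$, and also if $|\sS|=1$ and $\xi'''(0)>0$.
\end{proposition}

\begin{proof}
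Let $q^\be$ be a $0$-saddle. By Helly's theorem and Lemma~\ref{l.unif}, we can choose a sequence $\be\to\infty$ along which $q^\be$ converges almost everywhere to a nondecreasing right-continuous function $q$ on $\R_+$, and $g_i,g_i',A_i,B_i$ converge uniformly on $[0,T_i/2]$. We keep the same notation for the limits. On $[0,T_i/2]$, they satisfy the bounds of Lemma~\ref{l.unif} and $g_i''=A_i-m_iB_i$, where $m_i$ is associated with $q_i$. Let $\rho(z):=\max_{i\in\sS_0}q_i(z)$. By \eqref{e.crit} and $\sfd\ge2$,
\begin{equation}\label{e.slave}
q_i\le C\rho^2\qquad\text{for }i\notin\sS_0.
\end{equation}

\smallskip\noindent\emph{Step 1.} Suppose that $\rho(s)=0$ for some $s\in(0,1]$. Then $q^\be\to0$ on $[0,s)$, and
\begin{equation*}
M(\al^{q^\be})\le\xi(p^\be(0))\le\sum_i\lam_iq_i^\be(0)\longrightarrow0.
\end{equation*}
Lemma~\ref{l.comp} gives $2P_\be(s)\le2P_\be(0)+sM(\al^{q^\be})+\int_0^s\sum\lam_iq_i^\be$. Hence $P(s)=\gs$.

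From now on, we assume that $\rho(z)>0$ for every $z>0$. Lemma~\ref{l.gain} applies for large $\be$ with $\ell=\rho(s/3)/2$, and gives
\begin{equation}\label{e.low}
P(s)\ge\gs+cs^2\rho(s/3)^3.
\end{equation}
By Proposition~\ref{p.fifth} and \eqref{e.slave}, this implies $|q(z)|\le Cz$ for small $z$. For such $z$, both $q(z)$ and $q(z-)$ satisfy \eqref{e.crit} and maximize $\Theta$ on $\prod_i[0,T_i/2]$, since these conditions pass to the limit. The maximum equals $\Theta(q(0))=\Theta(0)=0$. In view of \eqref{e.low}, our goal is to show that $\rho(z)\ge cz$ for small $z$.

\smallskip\noindent\emph{Step 2.} We show that $q$ is continuous near $0$. Suppose that $v:=p(z)-p(z-)\ne0$ for a small $z$, and let $f(\theta):=\hat\Theta(p(z-)+\theta v)$ on $[0,1]$. Then $f\le0$, and $f$ and $f'$ vanish at both endpoints. On $(q_i(z-),q_i(z))$, we have $m_i=z$, so $g_i''$ is Lipschitz there. Almost everywhere on this interval,
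\begin{equation*}
-\tau_i'''\circ g_i=\frac{(A_i'-zB_i')g_i'-3(g_i'')^2}{(g_i')^5}.
\end{equation*}
For $i\in\sS_0$, this is at least $c$, because $A_i'\ge c$ and $|g_i''|\le Cz$. For $i\notin\sS_0$, it is bounded. In that case, the gradient of $\dr_i\xi$ is $O(z)$ on the segment, so \eqref{e.crit} gives $v_i\le Cz|v|$. Finally, the fourth derivative of $\xi$ in the direction $v\ge0$ is nonnegative. Hence $f''''\ge c|v|^4$. Integrating by parts, we reach the contradiction
\begin{equation*}
24\int_0^1f=\int_0^1\theta^2(1-\theta)^2f''''(\theta)\d\theta>0.
\end{equation*}

\smallskip\noindent\emph{Step 3.} We fix a small $z>0$, omit it from the notation, and show that
\begin{equation}\label{e.cubic}
\xi_3(p)\le C\rho^4.
\end{equation}
For $i,j\in\sS_0$, let $Q_{ij}:=\1_{\{i=j\}}\lam_i/g_i'(0)-\dr_i\dr_j\xi(g(0))$. Expanding $\hat\Theta\le0$ at $g(0)$ gives $x\cdot Qx\ge0$ for $x\in\R_+^{\sS_0}$. As its off-diagonal entries are nonpositive, $Q$ is positive semidefinite. By \eqref{e.crit} and Taylor's formula,
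\begin{equation*}
\sum_{j\in\sS_0}Q_{ij}p_j=\Big(\dr_i\xi(p)-\sum_{j\in\sS_0}\dr_i\dr_j\xi(g(0))p_j\Big)+\frac{\lam_i}{g_i'(0)}\int_0^{q_i}(q_i-t)g_i''(t)\d t.
\end{equation*}
Using \eqref{e.slave}, the positivity of the coefficients of $\xi$, and $m_i\le z$ on $[0,q_i)$, we obtain
\begin{equation}\label{e.Q}
\dr_i\xi_3(p)-Czp_i^2\le\sum_{j\in\sS_0}Q_{ij}p_j\le C\rho^2.
\end{equation}
We split $Q$ into irreducible blocks. On an invertible block, \eqref{e.Q} gives $p_i\le C\rho^2$. On any block, the $p_i$ are comparable to each other, since $Cp_i\ge\dr_i\xi(p)\ge-Q_{ij}p_j$ for $j\ne i$. A singular block has a null vector with positive entries, by the Perron--Frobenius theorem. Pairing \eqref{e.Q} with this vector gives $\dr_i\xi_3(p)\le Czp_i^2$ for every $i$ in that block.

Now $\xi_3(p)$ is a finite sum of products $p_ip_jp_l$ with $i,j,l\in\sS_0$, whose coefficients lie in $[c,C]$ by Lemma~\ref{l.unif}(2). In such a product, let $p_i$ be the smallest factor. If $i$ is in an invertible block, then the product is $O(\rho^4)$. Otherwise, $cp_i^2\le\dr_i\xi_3(p)\le Czp_i^2$, so $p_i=0$. This proves \eqref{e.cubic}.

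If $\sfd\ge3$, then $Q$ is diagonal and invertible, so $\rho\le C\rho^2$. If $|\sS|=1$ and $\xi'''(0)>0$, then \eqref{e.cubic} gives the same bound. It contradicts $0<\rho\le Cz$ for small $z$, which proves the last sentence of the proposition.

\smallskip\noindent\emph{Step 4.} We conclude. By \eqref{e.crit} and \eqref{e.cubic}, $\sum_{i\in\sS_0}\lam_ip_iq_i=2\xi(p)+O(\rho^4)$. Together with $\Theta(q)=0$ and \eqref{e.slave}, this yields
\begin{equation*}
\sum_{i\in\sS_0}\lam_i\int_0^{q_i}t(q_i-t)(m_iB_i-A_i)\d t
=\sum_{i\in\sS_0}\lam_i\Big(p_iq_i-2\int_0^{q_i}t\d g_i(t)\Big)=O(\rho^4).
\end{equation*}
We have $A_i(t)\le Ct$ and $B_i\ge c$. Therefore $m_i(\rho(z)/2)\le C\rho(z)$ for an index $i\in\sS_0$ with $q_i(z)=\rho(z)$. Given a sufficiently small $z'>0$, Step~2 lets us choose a small $z$ with $\rho(z)=2\rho(z')$. Then $z'\le m_i(\rho(z'))\le C\rho(z')$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.exp}]
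Suppose that $\sfd\le1$, and take a $0$-saddle $q$. If $\sfd=0$, then $\Theta(0)\ge c$ by Lemma~\ref{l.unif}(2). If $\sfd=1$, let $j\in\sS_0$ appear in $\xi_1$, and let $t$ have $t_j=\delta$ and all other coordinates equal to zero. Lemma~\ref{l.unif} gives $\Theta(t)\ge c\delta-C\delta^2$. In both cases, $M(\al^q)\ge c$, and so $P(s)\ge\gs+cs$ by \eqref{e.Plim}. By convexity, this holds for all $s\ge0$. Lemma~\ref{l.dual} and \eqref{e.Pbounds} then give $\kappa=2$.

Suppose that $\sfd\ge2$. In the first alternative of Proposition~\ref{p.dich}, Lemma~\ref{l.dual} and \eqref{e.Pbounds} give $\kappa=1$. In the second, $P(s)-\gs\le Cs^5$ on $[0,1]$ by Proposition~\ref{p.fifth}, and $P(s)-\gs\ge c\min(s^5,s)$ on $\R_+$ by convexity. Lemma~\ref{l.dual} then gives $\kappa=6/5$.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{AL} P.~M. Aronow and P. Lopatto. Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model. Preprint, arXiv:2609.09103, 2026.

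\bibitem{AC1} A. Auffinger and W.-K. Chen. On properties of Parisi measures. \emph{Probab. Theory Related Fields}, 161:817--850, 2015.

\bibitem{AC2} A. Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.}, 335:1429--1444, 2015.

\bibitem{BM} J. Boursier and J.-C. Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. Preprint, arXiv:2610.18350, 2026.

\bibitem{CGKLM} H.-B. Chen, A. Guionnet, J. Ko, B. Lacroix-A-Chez-Toine, and J.-C. Mourrat. One-sided large deviations for the ground-state energy of spin glasses. Preprint, arXiv:2603.06368, 2026.

\bibitem{CHI} H.-B. Chen, F.-H. Ho, and V. Issa. Free energy of non-convex vector spin glasses. Preprint, arXiv:2610.18744, 2026.

\bibitem{CIM} H.-B. Chen, V. Issa, and J.-C. Mourrat. Free energy of non-convex multi-species spin glasses with centered Ising spins. Preprint, arXiv:2606.16636, 2026.

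\bibitem{Derrida} B. Derrida. Random-energy model: limit of a family of disordered models. \emph{Phys. Rev. Lett.}, 45:79--82, 1980.

\bibitem{JT} A. Jagannath and I. Tobasco. A dynamic programming approach to the Parisi functional. \emph{Proc. Amer. Math. Soc.}, 144:3135--3150, 2016.

\bibitem{Kondor} I. Kondor. Parisi's mean-field solution for spin glasses as an analytic continuation in the replica number. \emph{J. Phys. A}, 16:L127--L131, 1983.

\bibitem{Lop} P. Lopatto. Full replica symmetry breaking in the Sherrington--Kirkpatrick model. Preprint, arXiv:2607.11756, 2026.

\bibitem{M21} J.-C. Mourrat. Nonconvex interactions in mean-field spin glasses. \emph{Probab. Math. Phys.}, 2:281--339, 2021.

\bibitem{M23} J.-C. Mourrat. Free energy upper bound for mean-field vector spin glasses. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 59:1143--1182, 2023.

\bibitem{Muninv} J.-C. Mourrat. Un-inverting the Parisi formula. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 61:2709--2720, 2025.

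\bibitem{Pan05} D. Panchenko. A question about the Parisi functional. \emph{Electron. Commun. Probab.}, 10:155--166, 2005.

\bibitem{Pan} D. Panchenko. \emph{The Sherrington--Kirkpatrick model}. Springer, New York, 2013.

\bibitem{Panmulti} D. Panchenko. The free energy in a multi-species Sherrington--Kirkpatrick model. \emph{Ann. Probab.}, 43:3494--3513, 2015.

\bibitem{PR} G. Parisi and T. Rizzo. Large deviations in the free energy of mean-field spin glasses. \emph{Phys. Rev. Lett.}, 101:117205, 2008.

\bibitem{Pei} Y.~R. Pei. Upper deviations of the Sherrington--Kirkpatrick free energy: the fifth-order law and the onset of constrained Parisi measures. Preprint, arXiv:2610.06480, 2026.

\bibitem{Tal} M. Talagrand. Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis. \emph{J. Stat. Phys.}, 126:837--894, 2007.

\end{thebibliography}
\end{document}
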